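\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assu}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{On the Landau limit for the Coulomb particle system\\ with weak noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
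We derive the nonlinear, spatially homogeneous Landau equation from $N$ Newtonian particles in the mean-field scaling. The particles move on the three-dimensional torus and interact through the Coulomb or the gravitational force, with a blob size $N^{-\delta}$, $0<\delta<\frac9{25}$. Their velocities are perturbed by a stationary noise of arbitrarily small amplitude, which does not accumulate in time. We show that on the time scale $N/\log N$ the empirical measure leaves the mean-field solution and follows the Landau equation, with the Coulomb logarithm and the constant predicted by kinetic theory. The result holds on every kinetic time interval on which the limit is smooth and Penrose stable, with no assumption of closeness to equilibrium.
\end{abstract}

\section{Introduction}
A plasma or a cluster of stars is described microscopically by Newton's equations
\begin{equation}\label{IBM}
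dx_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j\ne i}K(x_i-x_j)\,dt+dw_i,\qquad K(x)=a\frac{x}{|x|^3}.
\end{equation}
Here $a>0$ for charges, $a<0$ for masses, and the $w_i$ are independent random perturbations. Kinetic theory attaches two equations to \eqref{IBM}. On times of order one the particles follow the Vlasov--Poisson equation, with a Fokker--Planck term if the $w_i$ are Brownian. Landau \cite{La} and Chandrasekhar \cite{Ch} predicted that the mean-field description expires at times of order $N/\log N$. By then the small deflections in binary encounters have added up, and a spatially homogeneous system should obey the \emph{Landau equation}
\begin{equation}\label{landau}
\partial_\theta f=\nabla_v\cdot\int_{\RR^3}A(v-v_*)(\nabla_v-\nabla_{v_*})\big(f(v)f(v_*)\big)\,dv_*,\qquad A(u)=\frac1{|u|}\Big(I-\frac{u\otimes u}{|u|^2}\Big).
\end{equation}
The purpose of this paper is to prove this second prediction for a regularized force and a weak noise.

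The first prediction has been studied intensively. Lazarovici and Pickl \cite{LP} proved it for a cut-off $N^{-\delta}$ with $\delta<\frac13$. Huang, Liu and Pickl \cite{HLP} reached $\delta<\frac{19}{54}$ by observing that Brownian mixing cancels the leading order of the singular part of the force. Their observation is our starting point. Feistl-Held and Pickl \cite{FP} allow $\delta<\frac5{12}$ without noise. Without cut-off, Feng and Wang \cite{FW2} treat the repulsive noisy system for short times, Duerinckx and Jabin \cite{DJ} the two-dimensional case, and Nam and Nguyen \cite{NN} sub-Coulomb forces with vanishing noise. All these results concern bounded time intervals.

Much less is known about the second prediction. For smooth potentials, Duerinckx \cite{Du} identified the first correction to the mean-field limit, and Duerinckx and Saint-Raymond \cite{DS} followed it in a linearized setting up to a small power of $N$. In the weak-coupling scaling there is the consistency result \cite{BPS}. Kinetic times have been reached for truncated hierarchies \cite{VW,DL}, and for a test particle in a given random field \cite{KP}. Equation \eqref{landau} has also been derived from Kac-type systems \cite{MPS,FW1,Ta}, whose generator already contains the collision operator. To our knowledge, the nonlinear equation \eqref{landau} has not been obtained on the kinetic time scale from particles driven by the Coulomb force, with or without noise and cut-off.

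We use the noise in the spirit of Olla, Varadhan and Yau \cite{OVY} (see also \cite{Re,LO}): it provides mixing and is absent from the limit equation. A Brownian motion of fixed intensity is unsuitable, since on the kinetic time scale it would overwhelm the collisions. We therefore replace it by its stationary version.

Section \ref{intro1} defines the particle system, Section \ref{intro2} describes the limit equation, and Section \ref{intro3} states the results.

\subsection{Microscopic random particle system}\label{intro1}
Let $\TT^3=\RR^3/\ZZ^3$ and $\ZZ_*=2\pi\ZZ^3\setminus\{0\}$. Fix a radial function $\psi\in C_c^\infty(\RR^3)$ with $0\le\psi\le1$ and $\psi(0)=1$. The periodic force with blob size $b=N^{-\delta}$ is
\[
K^N(x)=\sum_{k\in\ZZ_*}\hat K_ke^{ik\cdot x},\qquad \hat K_k=-4\pi ia\,\psi(bk)\frac{k}{|k|^2}.
\]
It is odd, and $\norm{K^N}_2\le Cb^{-1/2}$, $\norm{K^N}_\infty\le Cb^{-2}$. We consider \eqref{IBM} with $K^N$ in place of $K$, where the $w_i$ are stationary Ornstein--Uhlenbeck processes of amplitude $\eps$ and correlation time $1/\eps$. In terms of $v_i:=V_i-w_i$ the system is
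\begin{equation}\label{sys}
\left\{\begin{aligned}
dx_i&=(v_i+w_i)\,dt,\\
dv_i&=E_t(x_i)\,dt,\qquad E_t(x):=\frac1N\sum_{j=1}^NK^N(x-x_j(t)),\\
dw_i&=-\eps w_i\,dt+\sqrt{2\eps^3}\,dB_i .
\end{aligned}\right.
\end{equation}
The $B_i$ are independent Brownian motions. All initial variables are independent: $x_i$ is uniform, $v_i$ has density $f_0$, and $w_i$ has the law $\gamma:=\mathcal N(0,\eps^2I)$.

On times short compared with $1/\eps$, the noise is that of \cite{HLP} with diffusion coefficient $\eps^3$. On longer times it stays of size $\eps$. Note that $v_i$ changes only through the pair forces.

\subsection{Classical solutions of the Landau equation}\label{intro2}
We write $\hat\nu(\eta)=\int e^{i\eta\cdot v}\nu(dv)$.
\begin{assu}\label{assum}
The probability densities $(f_\theta)_{\theta\in[0,T]}$ solve \eqref{landau} and are bounded in the Schwartz class. They satisfy the Penrose condition: for some $c_0>0$,
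\begin{equation}\label{penrose}
\Big|1+4\pi a\int_0^\infty e^{-\lambda r}\,r\,\hat f_\theta(rk)\,dr\Big|\ge c_0\qquad(\operatorname{Re}\lambda\ge0,\ k\in\ZZ_*,\ \theta\in[0,T]).
\end{equation}
\end{assu}
\begin{rmk}
By Guillen and Silvestre \cite{GS}, data bounded by a Maxwellian give a global smooth solution of \eqref{landau}, which is positive and of Schwartz class at positive times. So $T$ may be arbitrarily large. Condition \eqref{penrose} says that $f_\theta$ is linearly stable for the Vlasov--Poisson equation. It holds for every $a>0$ if $f_\theta$ is positive and radial \cite[Section 2]{MV}. It holds for any $f$ and either sign if $|a|\sup_{\theta,|\omega|=1}\int_0^\infty r|\hat f_\theta(r\omega)|\,dr<\pi$.
\end{rmk}

For fixed $\eps$ the noise smears the relative velocities. Let $M_\eps$ be the density of $\mathcal N(0,2\eps^2I)$ and let $G$ be its one-dimensional marginal. Put
\begin{equation}\label{Aeps}
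A_\eps(u):=A*M_\eps(u)=\frac1\pi\int_{S^2}\omega\otimes\omega\;G(\omega\cdot u)\,d\omega .
\end{equation}
Equation \eqref{landau} with $A_\eps$ in place of $A$ reads, in weak form,
\begin{equation}\label{landaueps}
\frac d{d\theta}\la f^\eps_\theta,\zeta\ra=\Q(f^\eps_\theta;\zeta),\qquad
\Q(\nu;\zeta):=\iint\nabla_v\cdot\big[A_\eps(v-v_*)(\nabla\zeta(v)-\nabla\zeta(v_*))\big]\nu(dv)\nu(dv_*),
\end{equation}
and we take $f_0^\eps=f_0$.

\subsection{Statement of the main results}\label{intro3}
Let $d$ be the bounded Lipschitz distance between probability measures. Define the Coulomb logarithm and the kinetic time by
\[
\Lambda:=2\pi a^2\log\frac1b=2\pi a^2\delta\log N,\qquad t_\theta:=\frac{\theta N}{\Lambda}.
\]
\begin{thm}\label{main}
Let $a\ne0$ and $0<\delta<\frac9{25}$, and let $f$ satisfy Assumption \ref{assum}. There are $\eps_0>0$ and $C$, depending only on $f$, $a$ and $T$, such that for every $0<\eps\le\eps_0$
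\[
\lim_{N\to\infty}\PP\bigg(\sup_{\theta\in[0,T]}d\Big(\frac1N\sum_{i=1}^N\delta_{(x_i(t_\theta),V_i(t_\theta))},\;dx\otimes f_\theta\Big)>C\eps\bigg)=0 .
\]
\end{thm}
\begin{cor}\label{cor}
There is a sequence $\eps_N\to0$ for which the supremum in Theorem \ref{main} tends to zero in probability. For this sequence and all $n$ and $\theta\le T$, the law of $(x_i,V_i)_{i\le n}$ at time $t_\theta$ converges weakly to $(dx\otimes f_\theta)^{\otimes n}$.
\end{cor}
These statements follow from the identification of the limit at fixed noise.
\begin{thm}\label{fixed}
Under the assumptions of Theorem \ref{main}, for every $0<\eps\le\eps_0$,
\[
\sup_{\theta\in[0,T]}d\Big(\frac1N\sum_{i=1}^N\delta_{(x_i(t_\theta),v_i(t_\theta))},\;dx\otimes f^\eps_\theta\Big)\longrightarrow0\quad\text{in probability.}
\]
\end{thm}
\begin{rmk}
The density $dx\otimes f_0$ is a stationary solution of the Vlasov--Poisson equation. Corollary \ref{cor} therefore gives the exact lifetime of the mean-field approximation for these data. It is valid on times $o(N/\log N)$, and it fails at times of order $N/\log N$ unless $f_0$ is Maxwellian. The range of $\delta$ contains that of \cite{HLP} and reaches below the typical distance $N^{-1/3}$ between neighbours.
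\end{rmk}
\begin{rmk}
We do not remove the noise or the cut-off. The amplitude $\eps$ tends to zero after $N\to\infty$, or along a sequence for which we give no rate. The data are spatially homogeneous, and we do not expect $\frac9{25}$ to be optimal.
\end{rmk}

\textbf{Strategy of the proof.} For a test function $\zeta$, the derivative of $\frac1N\sum_i\zeta(v_i)$ is $J_t=\frac1N\sum_iE_t(x_i)\cdot\nabla\zeta(v_i)$. We must compute the mean of $J_t$ with an error $O(1/N)$, at all times up to $N/\log N$.

$\bullet$ \emph{Stability} (Proposition \ref{stab}). The field stays below a small level $h$ on the whole interval. The noise controls its high frequencies and the Penrose condition its low frequencies. Only the last $O(\log^2N)$ units of time enter the estimate, so nothing accumulates.

$\bullet$ \emph{Consistency} (Proposition \ref{consis}). We evolve the pair observable $J_t$ backwards by the linearized flow, as in the formal quasilinear theory \cite{Kl}. The diagonal term gives the Landau operator, and a cubic term remains. To bound it, we hide the entire interaction of one particle with the others in the noise. By Girsanov's theorem this changes the law of the system only by about $h$. Partial Girsanov transforms of this kind appear in \cite{JTT}.

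$\bullet$ \emph{Convergence} follows from uniqueness for \eqref{landaueps}, and $\eps\to0$ from a maximum principle.

\section{Preliminaries}
Except in Section \ref{sec4} and Appendix \ref{app}, $\eps$ is fixed and the constants $C,c>0$ may depend on it. They never depend on $N$, which is taken large. We write $X\lesssim Y$ for $X\le C(\log N)^CY$. A quantity is \emph{negligible} if it is $O(N^{-n})$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

Let $z=(x,v,w)$. Let $\mu_t$ and $\nu_t$ be the empirical measures of the $z_j(t)$ and of the $v_j(t)$, and let $\F_t$ be the natural filtration. The letter $L$ denotes a dyadic number with $1\le L\le C/b$, and $|k|\sim L$ means $k\in\ZZ_*$, $L/2\le|k|\le2L$. Set
\[
\tau:=\log^2N,\qquad\Delta_L:=1+\frac{\tau L^3}N,\qquad h:=N^\kappa\Big(\frac{\Delta_{1/b}}{Nb}\Big)^{1/2}.
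\]
Thus $h^2=N^{2\kappa}(N^{\delta-1}+\tau N^{4\delta-2})$. Since $\delta<\frac9{25}$, we can fix $\kappa\in(0,\frac14)$ so small that
\begin{equation}\label{hcond}
h^2b^{-1/6}\le N^{-\frac12-\kappa}.
\end{equation}
Note also that $(Nb)^{-1/2}$ and $N^{-1}b^{-2}$ are at most $N^{-\kappa}h$.

\subsection{The free flow}
Let $P_r$ be the Markov semigroup of one particle of \eqref{sys} without force, and $\mathcal A$ its generator. Put
\[
e_{k,\eta,\xi}(z):=e^{i(k\cdot x+\eta\cdot v+\xi\cdot w)},\quad e_{k,\eta}:=e_{k,\eta,0},\quad\alpha_r:=\frac{1-e^{-\eps r}}\eps,\quad\beta_r:=\eps r-1+e^{-\eps r}.
\]
The free process is Gaussian, and
\begin{equation}\label{free}
P_re_{k,\eta,\xi}=e^{-q_r}e_{k,\eta+rk,\xi_r},\qquad\xi_r=e^{-\eps r}\xi+\alpha_rk,\qquad q_r=\eps^3\int_0^r|\xi_p|^2dp .
\end{equation}
Minimizing over $\xi$ gives $q_r\ge c|k|^2\min(r^3,r)$. Hence, for $k\in\ZZ_*$,
\begin{equation}\label{damp}
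e^{-q_r}\le Ce^{-cr|k|^{2/3}}.
\end{equation}
Averaging over $w$ improves the decay:
\begin{equation}\label{avg}
\int P_re_{k,\eta}\,\gamma(dw)=e^{-\beta_r|k|^2}e_{k,\eta+rk},\qquad e^{-\beta_r|k|^2}\le Ce^{-cr|k|}.
\end{equation}
Finally, given the initial point and $w(r)$, the position $x(r)$ is a periodized Gaussian of variance at least $cr$ when $r\ge1$. So if $|w(0)|\le N$ and $r\ge\tau$, the law of $(x(r),w(r))$ is at negligible total variation distance from $dx\otimes\gamma$. We call this the \emph{mixing property}.

\subsection{The linearized flow}
For a probability measure $\nu$ on $\RR^3$, let $\bar\mu:=dx\otimes\nu\otimes\gamma$ and
\[
\K\Phi(z'):=\int K^N(x-x')\cdot\nabla_v\Phi(z)\,\bar\mu(dz),\qquad
\mathcal G_k(r):=4\pi a\,\psi(bk)\,r\,e^{-\beta_r|k|^2}\hat\nu(rk).
\]
Then $\la\mu_t,\K\Phi\ra=\la\bar\mu,E_t\cdot\nabla_v\Phi\ra$, and \eqref{avg} gives $\K P_re_{k,0}=-\mathcal G_k(r)e_{k,0}$. The next lemma is proved in Appendix \ref{app}.
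\begin{lem}\label{pde}
There are $\eps_0>0$ and $C$, depending only on $f$, $a$ and $T$, such that the following holds for $\eps\le\eps_0$.
\begin{enumerate}[(i)]
\item On each interval $[0,\theta_1]\subset[0,T]$, \eqref{landaueps} has a unique continuous solution in probability measures. It satisfies $|f^\eps_\theta-f_\theta|\le C\eps^2(1+|v|)^{-6}$.
\item There is $r_0=r_0(\eps)>0$ with the following property. Let $\mathcal U$ be the set of $\nu$ such that $d(\nu,f^\eps_\theta)\le2r_0$ for some $\theta\le T$. For $\nu\in\mathcal U$, $k\in\ZZ_*$, $\operatorname{Re}\lambda\ge0$ and large $N$,
\[
\Big|1+\int_0^\infty e^{-\lambda r}\mathcal G_k(r)\,dr\Big|\ge\frac{c_0}2 .
\]
\end{enumerate}
\end{lem}
Let $S_r$ be the flow generated by $\mathcal A+\K$. We write $\partial:=\nabla_v-\nabla_w$ for the derivative in $v$ at fixed physical velocity $v+w$.
\begin{lem}\label{lin}
Let $\nu\in\mathcal U$, $k\in\ZZ_*$ and $|\eta|\le R$. Then
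\begin{equation}\label{Sr}
S_re_{k,\eta}=P_re_{k,\eta}+\int_0^r\rho(r-p)P_pe_{k,0}\,dp,\qquad|\rho(r)|\le C|k|^{-1}e^{-cr|k|}.
\end{equation}
Consequently $\Phi=S_re_{k,\eta}$ satisfies, for every $n\ge0$,
\begin{equation}\label{Sbound}
|\partial^n\Phi|+\frac{|\partial^n\nabla_v\Phi|+|\nabla_w\Phi|}{1+r|k|}\le C_ne^{-cr|k|^{2/3}}.
\end{equation}
The same bound with an extra factor $|k|^{-2}$ holds for $\Phi=(S_r-P_r)e_{k,\eta}$. The constants may depend on $R$.
\end{lem}
\begin{proof}
Duhamel's formula gives the identity in \eqref{Sr}, where $\rho+\mathcal G_k*\rho=\rho_0$ and
\[
\rho_0(r)=i\hat K_{-k}\cdot(\eta+rk)\,e^{-\beta_r|k|^2}\hat\nu(\eta+rk).
\]
By \eqref{avg}, both $|\rho_0|$ and $|\mathcal G_k|$ are at most $C|k|^{-1}e^{-cr|k|}$. For large $|k|$, Gronwall's lemma gives the bound on $\rho$.

For the finitely many remaining $k$ we argue as in \cite{MV}. The Laplace transform of $\mathcal G_k$ is holomorphic with bounded derivative on a half-plane $\operatorname{Re}\lambda>-c$. Hence Lemma \ref{pde}(ii) persists, with $c_0/4$, for $\operatorname{Re}\lambda\ge-c'$. By the Paley--Wiener theorem $e^{c'r}\rho$ is bounded in $L^2(\RR_+)$, uniformly in $\nu$. Inserting this in the equation for $\rho$ gives the pointwise bound.

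On $P_pe_{k,\eta}$, the operators $\nabla_v$, $\nabla_w$ and $\partial$ act as multiplication by $i(\eta+pk)$, $i\alpha_pk$ and $i(\eta+(p-\alpha_p)k)$. Moreover $(p-\alpha_p)|k|\le C(p|k|^{2/3})^2$. The remaining claims now follow from \eqref{damp} and \eqref{Sr}.
\end{proof}

\subsection{A sampling inequality}
Call points $y_1,\dots,y_N\in\TT^3$ \emph{$L$-regular} if every cube of side $1/L$ contains at most $C\Delta_LNL^{-3}$ of them. In that case
\begin{equation}\label{kernelsum}
\sup_x\frac1N\sum_j\frac{L^3}{(1+L|x-y_j|)^4}\le C\Delta_L .
\end{equation}
\begin{lem}\label{sieve}
Let the $y_j$ be $L$-regular, let $g$ be a trigonometric polynomial of degree at most $CL$, and let $c_j\in\mathbb C$. Then
\[
\frac1N\sum_j|g(y_j)|^2\le C\Delta_L\norm g_2^2,\qquad
\sum_{|k|\le CL}\Big|\frac1N\sum_jc_je^{ik\cdot y_j}\Big|^2\le C\Delta_L\max_j|c_j|^2 .
\]
\end{lem}
\begin{proof}
Write $g=g*\phi$ with $|\phi(x)|\le CL^3(1+L|x|)^{-4}$. Then $|g|^2\le C|g|^2*|\phi|$, and \eqref{kernelsum} gives the first bound. The second follows by duality.
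\end{proof}

\section{Proof of Theorem \ref{fixed}}
Define the stopping time
\[
t^\circ:=\min\Big\{t_T,\ \inf\big\{t\ge0:\ d(\nu_t,f^\eps_{\Lambda t/N})\ge r_0\big\}\Big\}.
\]
By the bounded differences inequality, $d(\nu_0,f_0)<r_0$ w.o.p.

\subsection{Stability}
\begin{proposition}\label{stab}(Stability)
W.o.p., for all $0\le t\le t^\circ+3\tau$ we have $\max_j|w_j(t)|\le N$ and
\begin{equation}\label{field}
\norm{E_t}_\infty\le h,\qquad\sup_y\frac1{N^2}\sum_j|K^N(y-x_j(t))|^2\le h^2 .
\end{equation}
Moreover, for all $L$ and all $|\eta|,|\xi|\le\tau^2$,
\begin{equation}\label{shell}
\sum_{|k|\sim L}|\la\mu_t,e_{k,\eta,\xi}\ra|^2\lesssim\frac{L^3}N+\Delta_Lh^2 .
\end{equation}
\end{proposition}
\begin{proof}
Let $t^*$ be the smaller of $t^\circ+3\tau$ and the first time $t\ge0$ at which $\norm{E_t}_\infty\ge h$. The initial law is invariant under the free flow. We may therefore start the system at time $-2\tau$ with this law, and apply the force $F_t:=1_{[0,t^*)}(t)E_t$. This system agrees with \eqref{sys} on $[0,t^*]$, and $|F|\le h$.

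W.o.p. all $|v_j|$ and $|w_j|$ are at most $N$, and the $w_j$ are $\frac13$-H\"older continuous with constant $N$. So each estimate below need only be proved w.o.p. for fixed parameters. A polynomially fine grid and a union bound then make it uniform. We repeatedly use that a continuous martingale $M$ satisfies $\PP(|M|\ge\lambda,\ \la M\ra\le\sigma^2)\le Ce^{-c\lambda^2/\sigma^2}$.

$\bullet$ \textit{Step 1: predicted positions.} We claim that for $t\ge-\tau$ and $0\le p\le\tau$ the points
\[
y_j(t,p):=x_j(t)+pv_j(t)+\alpha_pw_j(t)
\]
are $L$-regular. For $t'\in[t-\tau,t]$ put $r=t+p-t'$. By It\^o's formula,
\[
dy_j(t',r)=rF_{t'}(x_j)\,dt'+\sqrt{2\eps^3}\,\alpha_r\,dB_j ,
\]
and $r/\alpha_r\le C\tau$. Choose $n=\lceil\tau\rceil$ indices, condition on $\F_{t-\tau}$, and remove the drift for these indices by Girsanov's theorem. Under the new measure the chosen points are independent, with densities at most $2$ on $\TT^3$. The original measure has a density whose $L^q$ norm, for $q=\log N$, is at most $\exp(Cqn\tau^3h^2)\le2$.

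By H\"older's inequality, all $n$ points lie in a given cube of side $1/L$ with probability at most $2(2L^{-3})^{n(1-1/q)}\le(CL^{-3})^n$. So the number $X$ of points in the cube has $n$-th factorial moment at most $(CNL^{-3})^n$. Hence $X\le n+eCNL^{-3}$, except with probability $e^{-n}$. This proves the claim. With $p=0$, Lemma \ref{sieve} gives the second bound in \eqref{field}.

$\bullet$ \textit{Step 2: proof of \eqref{shell}.} For a test function $\Phi$ and $t\ge0$, It\^o's formula gives
\begin{equation}\label{duhamel}
\la\mu_t,\Phi\ra=\la\mu_{t-\tau},P_\tau\Phi\ra+\int_0^\tau\la\mu_{t-r},F_{t-r}\cdot\nabla_vP_r\Phi\ra\,dr+M,
\end{equation}
where $M$ is a stochastic integral with $\la M\ra=\frac{2\eps^3}N\int_0^\tau\la\mu_{t-r},|\nabla_wP_r\Phi|^2\ra\,dr$. Take $\Phi=e_{k,\eta,\xi}$. The first term is negligible by \eqref{damp}. By \eqref{free}, $\la M\ra\le1/N$, so $|M|\lesssim N^{-1/2}$.

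In the integral, $P_r\Phi(z_j)$ is $e^{-q_r}e^{ik\cdot y_j(t-r,r)}$ times a phase independent of $k$. By Lemma \ref{sieve}, the $\ell^2$ norm of the integral over $|k|\sim L$ is at most
\[
C\Delta_L^{1/2}h\int_0^\tau(|\eta|+rL)e^{-crL^{2/3}}dr\lesssim\Delta_L^{1/2}h .
\]

$\bullet$ \textit{Step 3: high frequencies of the field.} Let $K^L$ be a smooth Littlewood--Paley piece of $K^N$, and $E^L_t$ the corresponding piece of $E_t$. Apply \eqref{duhamel} to $\Phi(z)=K^L(y-x)$. Then $P_r\Phi(z_j)=\phi_r(y-y_j(t-r,r))$, where $\phi_r$ is a Gaussian smoothing of $K^L$. Poisson summation and \eqref{damp} give
\[
|\nabla\phi_r(x)|\le Ce^{-crL^{2/3}}L^3(1+L|x|)^{-4}.
\]
The derivatives $\nabla_v$ and $\nabla_w$ each bring a factor at most $r$. By \eqref{kernelsum}, the integral in \eqref{duhamel} is at most $Ch\Delta_LL^{-4/3}$, and $\la M\ra\le C\Delta_LL/N$. Therefore
\[
\sum_{L\ge L_0}\norm{E_t^L}_\infty\le CN^{-\kappa}h\log N+Ch\big(L_0^{-4/3}+\tau N^{-1}b^{-5/3}\big)\le\frac h4
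\]
if $L_0$ is a large enough constant.

$\bullet$ \textit{Step 4: low frequencies of the field.} Let $|k|\le2L_0$ and $0\le t\le t^*$. Define $\bar\mu$ and $S_r$ with $\nu=\nu_{t-2\tau}$. This measure belongs to $\mathcal U$, because $\nu$ moves by at most $3\tau h$ after $t^\circ$. With $t_0=\max(t-\tau,0)$, It\^o's formula gives
\begin{equation}\label{duhamelS}
\la\mu_t,e_{k,0}\ra=\la\mu_{t_0},S_{t-t_0}e_{k,0}\ra+\int_{t_0}^t\la\mu_{t'}-\bar\mu,E_{t'}\cdot\nabla_vS_{t-t'}e_{k,0}\ra\,dt'+M .
\end{equation}
By Lemma \ref{lin}, $\la M\ra\le C/N$. The first term is negligible if $t\ge\tau$. Otherwise it is $\lesssim N^{-1/2}$, by \eqref{Sr} and Hoeffding's inequality at time zero.

By \eqref{Sr}, the integral is a superposition, with total weight $\lesssim1$, of terms
\[
\la\mu_{t'}-\bar\mu,E_{t'}e_{k,\eta,\xi}\ra=\sum_{l\ne-k}\hat K_l\la\mu_{t'},e_{-l,0}\ra\la\mu_{t'},e_{k+l,\eta,\xi}\ra+\hat E_{t'}(-k)\,\la\mu_{t'}-\bar\mu,e_{0,\eta,\xi}\ra
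\]
with $|\eta|,|\xi|\le C\tau$. By \eqref{shell} and the Cauchy--Schwarz inequality, the sum over $l$ is
\[
\lesssim\sum_LL^{-1}\Big(\frac{L^3}N+\Delta_Lh^2\Big)\lesssim N^{-1}b^{-2}+h^2 .
\]
In the last term, $|\hat E_{t'}(-k)|\le h$ and $|v_j(t')-v_j(t-2\tau)|\le2\tau h$. Given $\F_{t-2\tau}$, the $w_j(t')$ are independent, with laws negligibly far from $\gamma$. By Hoeffding's inequality the last term is $\lesssim h^2$.

Altogether $|\la\mu_t,e_{k,0}\ra|\lesssim N^{-\kappa}h$. With Step 3, $\norm{E_t}_\infty\le h/2$ on $[0,t^*]$. By continuity, $t^*=t^\circ+3\tau$.
\end{proof}

\subsection{Consistency}
Let $\zeta(v)=e^{i\eta\cdot v}$ with $|\eta|\le R$. Constants may now depend on $R$. We have
\[
\frac d{dt}\la\nu_t,\zeta\ra=J_t:=\la\mu_t,E_t\cdot\nabla\zeta\ra .
\]
Write $\EE_s=\EE[\,\cdot\,|\F_s]$. The following lemma is the core of the paper, and is proved in Section \ref{prolem}.
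\begin{lem}\label{key}
Let $s\ge0$. On $\{s\le t^\circ\}$, outside an event whose probability is negligible uniformly in $s$,
\begin{equation}\label{keyeq}
\EE_s|J_{s+3\tau}|^2\lesssim N^{-1-\kappa},\qquad\Big|\EE_sJ_{s+3\tau}-\frac\Lambda N\Q(\nu_s;\zeta)\Big|\le\frac CN .
\end{equation}
\end{lem}
\begin{proposition}\label{consis}(Consistency)
Uniformly in $|\eta|\le R$,
\[
\EE\sup_{t\le t^\circ}\Big|\la\nu_t-\nu_0,\zeta\ra-\frac\Lambda N\int_0^t\Q(\nu_s;\zeta)\,ds\Big|\le\frac C{\log N}.
\]
\end{proposition}
\begin{proof}
We always have $|J_t|\le Cb^{-2}$, so events of negligible probability do not matter. By \eqref{field}, $\la\nu_t-\nu_0,\zeta\ra=\int_0^tJ_{s+3\tau}\,ds+O(\tau h)$ for $t\le t^\circ$. Put
\[
m_s:=1_{s\le t^\circ}\big(J_{s+3\tau}-\EE_sJ_{s+3\tau}\big).
\]
For each $r\in[0,3\tau)$, the variables $(m_{r+3n\tau})_{n\ge0}$ are martingale differences. Doob's inequality and the first bound in \eqref{keyeq} give
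\[
\EE\sup_{t\le t_T}\Big|\int_0^tm_s\,ds\Big|\lesssim\big(t_TN^{-1-\kappa}\big)^{1/2}\lesssim N^{-\kappa/2}.
\]
The second bound in \eqref{keyeq} contributes at most $Ct_T/N\le C/\log N$.
\end{proof}

\subsection{Convergence and the proof of Theorem \ref{fixed}}
For a continuous curve $(g_\theta)_{\theta\le\theta_1}$ of probability measures, with $\theta_1\le T$, define
\[
\mathcal R_g(\eta):=\sup_{\theta\le\theta_1}\Big|\hat g_\theta(\eta)-\hat g_0(\eta)-\int_0^\theta\Q(g_{\theta'};e^{i\eta\cdot v})\,d\theta'\Big| .
\]
\begin{lem}\label{compact}
For every $r>0$ there is $n$ such that
\[
d(g_0,f_0)+\int_{|\eta|\le n}\mathcal R_g(\eta)\,d\eta\le\frac1n\quad\text{implies}\quad\sup_{\theta\le\theta_1}d(g_\theta,f^\eps_\theta)<r .
\]
\end{lem}
\begin{proof}
Otherwise take a counterexample $g^n$ for each $n$, and extend it as a constant after its final time $\theta_1^n$. We may assume $\theta_1^n\to\theta_1$. Since $|\Q(g;e^{i\eta\cdot v})|\le C(|\eta|+|\eta|^2)$, averaging $1-\hat g^n_\theta(\eta)$ over a small ball shows that the measures $g^n_\theta$ are tight, uniformly in $\theta$. Testing against functions with compactly supported Fourier transform shows that the curves are asymptotically equicontinuous. So a subsequence converges uniformly in $\theta$. Because $A_\eps$ and $\nabla A_\eps$ are bounded and continuous, the limit solves \eqref{landaueps} on $[0,\theta_1]$. By Lemma \ref{pde}(i) it equals $f^\eps$ there, a contradiction.
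\end{proof}
Apply the lemma to $g_\theta=\nu_{t_\theta}$ up to the time $t^\circ$, with any $r<r_0$. By Proposition \ref{consis}, its hypothesis holds with probability tending to one. The conclusion forces $t^\circ=t_T$. Hence $\sup_{\theta\le T}d(\nu_{t_\theta},f^\eps_\theta)\to0$ in probability.

By \eqref{shell}, the coefficients $\la\mu_t,e_{k,\eta}\ra$ with fixed $k\ne0$ tend to zero, uniformly in $t\le t_T$ and locally uniformly in $\eta$. Together with the tightness of the velocity marginals, this gives the joint convergence in $(x,v)$. Theorem \ref{fixed} is proved.

\section{Proof of Theorem \ref{main}}\label{sec4}
The $w_i$ are independent stationary processes with $\EE|w_i|\le\sqrt3\,\eps$. Gaussian concentration on a fine grid of times shows that $\frac1N\sum_i|w_i(t)|\le2\eps$ for all $t\le t_T$, w.o.p. So replacing $v_i$ by $V_i$ moves the empirical measure by at most $2\eps$. By Lemma \ref{pde}(i), $d(f^\eps_\theta,f_\theta)\le C\eps^2$ with $C$ independent of $\eps$. Theorem \ref{main} now follows from Theorem \ref{fixed}.

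A diagonal argument gives the sequence in Corollary \ref{cor}. The convergence of the marginals follows by exchangeability \cite[Proposition 2.2]{Sz}.

\section{The proof of Lemma \ref{key}}\label{prolem}
Fix $s\ge0$ and a large integer $n$. We work on the event where $s\le t^\circ$, $\nu_s\in\mathcal U$, $\max_j|w_j(s)|\le N$, and the conditional probability given $\F_s$ that Proposition \ref{stab} fails is at most $N^{-n}$. By Markov's inequality this removes from $\{s\le t^\circ\}$ only an event of negligible probability. All observables below are bounded by $N^C$. We may thus use \eqref{field} on $[s,s+3\tau]$, at the price of errors which are an arbitrarily high power of $1/N$. We omit these errors from the notation.

The objects $\bar\mu$, $\K$ and $S_r$ are defined with $\nu=\nu_s$. We write $\norm X_{(s)}=(\EE_s|X|^2)^{1/2}$.

\subsection{Decoupling one particle}
Fix an index $i$. For $s\le t\le s+3\tau$ put
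\[
u_i:=\int_s^tE_{t'}(x_i)\,dt',\qquad u_j:=\frac1N\int_s^tK^N(x_j-x_i)\,dt'\quad(j\ne i).
\]
By \eqref{field},
\begin{equation}\label{cost}
\sum_j|u_j|^2+\sum_j|\dot u_j|^2\lesssim h^2 .
\end{equation}
For $u\in\RR^3$ let $u^\flat:=(0,u,-u)$, so that $\partial$ is the derivative in these directions. Define
\[
\tilde z_j:=z_j-u_j^\flat,\qquad\tilde Z:=(\tilde z_1,\dots,\tilde z_N),\qquad\tilde\mu:=\frac1N\sum_{j\ne i}\delta_{\tilde z_j},\qquad E^i:=\frac1N\sum_{j\ne i}K^N(\cdot-x_j).
\]
Positions and physical velocities are unchanged, and $\tilde v_i=v_i(s)$. We have $E^i(x_i)=E(x_i)$ and $\norm{E^i}_\infty\le2h$. Moreover, by \eqref{cost} and the Cauchy--Schwarz inequality,
\begin{equation}\label{close}
\norm{E-E^i}_2\le hN^{-1/2},\qquad|\la\mu-\tilde\mu,\varphi\ra|\lesssim hN^{-1/2}\big(\norm\varphi_\infty+\norm{\partial\varphi}_\infty\big).
\end{equation}
For a function $\Theta(z_1,\dots,z_N)$, let $\Pi\Theta$ be its integral over $(x_i,w_i)$ with respect to $dx\otimes\gamma$.
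\begin{lem}\label{cavity}
Let $s+\tau\le t\le s+3\tau$ and $|\Theta|\le N^C$. Then
\begin{enumerate}[(i)]
\item $|\EE_s(\Theta-\Pi\Theta)(\tilde Z)|\lesssim h\,\norm{(\Theta-\Pi\Theta)(\tilde Z)}_{(s)}$;
\item if $\Theta\ge0$, then $\EE_s\Theta(\tilde Z)\le4\,\EE_s\Pi\Theta(\tilde Z)$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider the system \eqref{sys} from which the interaction between $i$ and all other particles has been deleted. The process $\tilde Z$ solves this system, driven by
\[
\tilde B_j=B_j+(2\eps^3)^{-1/2}\int_s^t(\dot u_j+\eps u_j)\,dt' .
\]
Stop these shifts at the first time \eqref{field} fails, and let $\tilde Z$ be the solution driven by the stopped $\tilde B$. This changes $\tilde Z$ only on the exceptional event.

By Girsanov's theorem, the $\tilde B_j$ are independent Brownian motions under a measure with density $D=\exp(M-\frac12\la M\ra)$. By \eqref{cost}, $\la M\ra\lesssim h^2$. Hence $\norm{D-1}_{(s)}\lesssim h$, and $\frac12\le D\le2$ w.o.p. under both measures. Under the new measure, particle $i$ is free and conditionally independent of the others. So $\EE_s[D(\Theta-\Pi\Theta)(\tilde Z)]$ is negligible by the mixing property. Now (i) follows from the Cauchy--Schwarz inequality, and (ii) from $\frac12\le D\le2$.
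\end{proof}

\subsection{Second moments}
\begin{lem}\label{second}
Let $s+\tau\le t\le s+3\tau$. Let $\varphi(z)$ be an $\F_s$-measurable vector field with $|\varphi|+|\partial\varphi|\le1$. Then $X:=\la\mu_t-\bar\mu,E_t\cdot\varphi\ra$ satisfies $\norm X_{(s)}^2\lesssim N^{-1-\kappa}$.
\end{lem}
\begin{proof}
Write $X=\frac1N\sum_iX_i$, where
\[
X_i=E(x_i)\cdot\varphi(z_i)-\int E(x)\cdot\varphi(x,v_i(s),w)\,dx\,\gamma(dw),\qquad|X_i|\le2h .
\]
Fix $i$, and let $\Theta=E^i(x_i)\cdot\varphi(z_i)$. By \eqref{cost} and \eqref{close}, $|X_i-(\Theta-\Pi\Theta)(\tilde Z)|\lesssim h^2$.

Next, $\tilde X:=\la\tilde\mu-\bar\mu,E^i\cdot\varphi\ra$ is a function of $(\tilde z_j)_{j\ne i}$ only. By \eqref{field}, $\la\mu,|E-E^i|\ra\le hN^{-1/2}$. With \eqref{close} this gives $|X-\tilde X|\lesssim hN^{-1/2}$. Apply Lemma \ref{cavity}(i) to the product of $\Theta$ and the complex conjugate of $\tilde X$. We obtain
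\[
|\EE_s[\overline XX_i]|\lesssim h^2N^{-1/2}+h^2\norm X_{(s)} .
\]
Averaging over $i$ yields $\norm X_{(s)}^2\lesssim h^2N^{-1/2}+h^4$. Now use \eqref{hcond}.
\end{proof}
Since $\la\bar\mu,E\cdot\nabla\zeta\ra=0$, the choice $\varphi=c\nabla\zeta$ proves the first bound in \eqref{keyeq}.

The lemma also controls each Fourier mode. Let $s+2\tau\le t\le s+3\tau$, $r\ge0$, $k\in\ZZ_*$ and $\eta'\in\{0,\eta\}$. Write the analogue of \eqref{duhamelS} on $[t-\tau,t]$ for the test function $S_re_{k,\eta'}$. By \eqref{Sbound}, the initial term is negligible and $\la M\ra\le C/N$. By \eqref{Sbound} and Lemma \ref{second}, the integral has norm at most $CN^{-1/2}\int_0^\infty(1+p|k|)e^{-cp|k|^{2/3}}dp$. Thus
\begin{equation}\label{modes}
\norm{\la\mu_t,S_re_{k,\eta'}\ra}_{(s)}\le CN^{-1/2}.
\end{equation}

\subsection{The cubic term}
For a kernel $\chi$ let $U_t[\chi]:=N^{-2}\sum_{i\ne j}\chi(z_i(t),z_j(t))$. Then $J_t=U_t[\chi_0]$, where
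\[
\chi_0(z,z')=\tfrac12K^N(x-x')\cdot(\nabla\zeta(v)-\nabla\zeta(v')).
\]
Evolve this symmetric kernel by the linearized flow in both variables:
\begin{equation}\label{chi}
\chi_r:=(S_r\otimes S_r)\chi_0=\frac i2\sum_k\eta\cdot\hat K_k\,\big(S_re_{k,\eta}\otimes S_re_{-k,0}-S_re_{k,0}\otimes S_re_{-k,\eta}\big).
\end{equation}
Below, $\nabla_v$ and $\K$ act on the first argument of $\chi_r$. Set
\[
Y(z):=\frac1N\sum_j\nabla_v\chi_r(z,z_j),\qquad Y^i(z):=\frac1N\sum_{j\ne i}\nabla_v\chi_r(z,z_j).
\]
Let $t=s+3\tau$. The term $U_{t-\tau}[\chi_\tau]$ is negligible by \eqref{Sbound}. So It\^o's formula gives
\begin{equation}\label{itoU}
\EE_sJ_t=2\int_0^\tau\EE_s\Big[\frac1N\sum_iE(x_i)\cdot Y^i(z_i)-U[\K\chi_r]\Big]dr ,
\end{equation}
where the particles in the integrand are taken at time $t-r$. Define
\[
\sigma_r^2:=\sum_{k\in\ZZ_*,\,|k|\le C/b}|k|^{-2}(1+r|k|)^2e^{-cr|k|^{2/3}}.
\]
Splitting into dyadic shells, we find
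\begin{equation}\label{sigma}
\int_0^\infty\sigma_r\,dr\le C\sum_LL^{1/2}\int_0^\infty(1+rL)e^{-crL^{2/3}}dr\le Cb^{-1/6}.
\end{equation}
\begin{lem}\label{cubic}
For $0\le r\le\tau$, at time $t-r$,
\[
\Big|\EE_s\Big[\frac1N\sum_iE(x_i)\cdot Y^i(z_i)-\la\bar\mu,E\cdot Y\ra\Big]\Big|\lesssim h^2N^{-1/2}\sigma_r .
\]
\end{lem}
\begin{proof}
Fix $i$ and let $\tilde Y(z):=\la\tilde\mu,\nabla_v\chi_r(z,\cdot)\ra$. Let $\partial'$ denote $\partial$ in the second argument, and define
\[
Y^*(z):=\sup_{|u|\le1}\big(|\tilde Y|+|\partial\tilde Y|\big)(z+u^\flat),\qquad
\chi^*(z,z'):=\sup_{|u|,|u'|\le1}|\partial'\nabla_v\chi_r(z+u^\flat,z'+u'^\flat)| .
\]
We bound the suprema by Sobolev's inequality in $u$ and $u'$, and then apply Plancherel's theorem in $x$ to \eqref{chi}. By \eqref{Sbound}, any number of derivatives $\partial,\partial'$ costs only a constant. By \eqref{close}, the bound \eqref{modes} also holds for $\tilde\mu$. Hence
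\[
\EE_s\sup_{v,w}\int|Y^*|^2dx\le\frac{C\sigma_r^2}N,\qquad\sup_{v,w,z'}\int|\chi^*|^2dx\le C\sigma_r^2 .
\]
Lemma \ref{cavity}(ii) turns these into
\begin{equation}\label{star}
\norm{Y^*(\tilde z_i)}_{(s)}\le C\sigma_rN^{-1/2},\qquad\norm{\chi^*(\tilde z_i,\tilde z_j)}_{(s)}\le C\sigma_r\quad(j\ne i).
\end{equation}

We now make three replacements. First,
\[
|Y^i(z_i)-\tilde Y(\tilde z_i)|\le|u_i|\,Y^*(\tilde z_i)+\frac1N\sum_{j\ne i}|u_j|\,\chi^*(\tilde z_i,\tilde z_j).
\]
By \eqref{cost}, \eqref{star} and the Cauchy--Schwarz inequality, the right side has norm $\lesssim hN^{-1/2}\sigma_r$. Since $|E|\le h$, we may replace $E(x_i)\cdot Y^i(z_i)$ by $E^i(x_i)\cdot\tilde Y(\tilde z_i)$ within the stated error.

Second, this last quantity and its average over $(x_i,\tilde w_i)$ both have norm at most $Ch\sigma_rN^{-1/2}$. By Lemma \ref{cavity}(i), we may replace it by
\[
\int E^i(x)\cdot\tilde Y(x,v_i(s),w)\,dx\,\gamma(dw).
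\]
Third, \eqref{close} and Plancherel's theorem give $\norm{Y-\tilde Y}_{L^2(dx)}\lesssim hN^{-1/2}\sigma_r$, uniformly in $(v,w)$. Also $\norm{E-E^i}_2\le h^2$. So we may replace $E^i$ and $\tilde Y$ by $E$ and $Y$. The average of the result over $i$ is $\la\bar\mu,E\cdot Y\ra$.
\end{proof}
By the definition of $\K$,
\[
\la\bar\mu,E\cdot Y\ra=\frac1{N^2}\sum_{l,j}\K\chi_r(z_l,z_j)=U[\K\chi_r]+\frac1N\la\mu,\Psi_r\ra,\qquad\Psi_r(z):=\K\chi_r(z,z).
\]
The term $U[\K\chi_r]$ cancels in \eqref{itoU}. By \eqref{sigma} and \eqref{hcond}, the errors from Lemma \ref{cubic} add up to $\lesssim N^{-1-\kappa}$. Therefore
\begin{equation}\label{diag}
\EE_sJ_t=\frac2N\int_0^\tau\EE_s\la\mu_{t-r},\Psi_r\ra\,dr+o(1/N).
\end{equation}

\subsection{The Coulomb logarithm}
Let $\Psi^0_r$ be defined like $\Psi_r$, with $P_r$ in place of $S_r$ in \eqref{chi}. The operator $\K$ costs a factor $|k|^{-1}$ and one derivative $\nabla_v$. By the last statement of Lemma \ref{lin},
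\[
\int_0^\infty\norm{\Psi_r-\Psi_r^0}_\infty dr\le C\sum_k|k|^{-4}\int_0^\infty(1+r|k|)e^{-cr|k|^{2/3}}dr\le C\sum_k|k|^{-13/3}\le C .
\]
Thus collective screening contributes only $O(1/N)$ to \eqref{diag}.

The function $\Psi^0_r$ depends only on $(v,w)$. Since $\K$ averages over $\gamma$, \eqref{avg} gives
\[
\int_0^\infty\big(\norm{\Psi^0_r}_\infty+\norm{\nabla_v\Psi^0_r}_\infty\big)dr\le C\sum_{|k|\le C/b}|k|^{-3}\le C\log N .
\]
We have $|v_j(t-r)-v_j(s)|\le3\tau h$, and the conditional law of $w_j(t-r)$ is negligibly far from $\gamma$. So we may replace $\mu_{t-r}$ by $\bar\mu$ in \eqref{diag} and extend the integral to infinity. Using \eqref{avg} in both variables,
\begin{equation}\label{almost}
\EE_sJ_t=\frac1N\iint\nabla_v\cdot\big[B^N(v-v_*)(\nabla\zeta(v)-\nabla\zeta(v_*))\big]\nu_s(dv)\nu_s(dv_*)+O(1/N),
\end{equation}
where
\[
B^N(u)=16\pi^2a^2\sum_k\psi(bk)^2\frac{k\otimes k}{|k|^4}\int_0^\infty\cos(rk\cdot u)\,e^{-2\beta_r|k|^2}dr .
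\]
It remains to show that $B^N=\Lambda A_\eps+O(1)$ in $W^{1,\infty}(\RR^3)$.

Since $0\le\eps^2r^2-2\beta_r\le Cr^3$, replacing $2\beta_r$ by $\eps^2r^2$ changes the $k$-th summand and its gradient in $u$ by $O(|k|^{-4})$. This is summable. With $\omega=k/|k|$, the integral in $r$ then equals $\pi|k|^{-1}G(\omega\cdot u)$. Hence
\[
B^N(u)=16\pi^3a^2\sum_k\psi(bk)^2|k|^{-3}\,\omega\otimes\omega\;G(\omega\cdot u)+O(1).
\]
The functions $G$ and $G'$ have bounded variation, so they are superpositions of indicators of half-lines. A set $\{k:\omega\cdot u>\lambda\}$ is bounded by a circular cone. That cone meets $O(L^2)$ lattice cells in the shell $|k|\sim L$, uniformly in $u$ and $\lambda$. So on this shell the sum differs from $(2\pi)^{-3}$ times the corresponding integral by $O(1/L)$, and the same holds after differentiation in $u$. Integrating in $|k|$ and using \eqref{Aeps},
\[
B^N(u)=2a^2\log\frac1b\int_{S^2}\omega\otimes\omega\;G(\omega\cdot u)\,d\omega+O(1)=\Lambda A_\eps(u)+O(1).
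\]
With \eqref{almost}, this proves the second bound in \eqref{keyeq} and completes the proof of Lemma \ref{key}.

\appendix
\section{Proof of Lemma \ref{pde}}\label{app}
Here constants are independent of $\eps$ unless written $C_\eps$.

\emph{Existence and uniqueness.} Given a curve $g$ of probability measures, let $\mathcal Tg$ be the law of the diffusion started from $f_0$ with generator
\[
(A_\eps*g):\nabla^2+2(\nabla\cdot A_\eps*g)\cdot\nabla .
\]
By \eqref{Aeps}, $A_\eps=\int\varsigma\otimes\varsigma\,d\omega$ with $\varsigma=\omega\sqrt{G(\omega\cdot u)/\pi}$, which is bounded together with all its derivatives in $u$. So the backward Kolmogorov equation preserves $C_b^4$, and the forward equation has a unique solution in probability measures. Solutions of \eqref{landaueps} are therefore exactly the fixed points of $\mathcal T$. Testing with backward solutions gives, in the norm dual to $C^4_b$,
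\[
\norm{(\mathcal Tg-\mathcal Tg')_\theta}\le C_\eps\int_0^\theta\norm{g_{\theta'}-g'_{\theta'}}\,d\theta' .
\]
Hence there is a unique fixed point $f^\eps$.

\emph{Comparison with $f$.} Since $\nabla^2:A=-8\pi\delta_0$, the function $f^\eps$ solves
\[
\partial_\theta f^\eps=(A_\eps*f^\eps):\nabla^2f^\eps+8\pi(M_\eps*f^\eps)f^\eps .
\]
This is a linear equation with smooth bounded coefficients, so $f^\eps$ is smooth and rapidly decreasing. The difference $D=f^\eps-f$ satisfies
\[
\partial_\theta D=(A_\eps*f^\eps):\nabla^2D+8\pi(M_\eps*f^\eps)D+(A*H):\nabla^2f+8\pi Hf,\qquad H=M_\eps*f^\eps-f .
\]
Let $m(\theta)=\sup_v(1+|v|^2)^3|D|$. Then $\norm H_1+\norm H_\infty\le C(m+\eps^2)$. As long as $m\le1$, the coefficients of the first two terms are bounded by $C$, and the last two terms are at most $C(m+\eps^2)(1+|v|^2)^{-3}$. The maximum principle with barrier $(1+|v|^2)^{-3}$ gives $m(\theta)\le C\int_0^\theta(m+\eps^2)$. For small $\eps$, Gronwall's lemma yields $m\le C\eps^2$ on $[0,T]$. This proves (i).

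\emph{The Penrose condition.} Put $\omega=k/|k|$ and $p=r|k|$. Then
\[
c\min\big((\eps p)^2,\eps p\big)\le\beta_r|k|^2\le(\eps p)^2 .
\]
We pass from the integral in \eqref{penrose} to the Laplace transform of $\mathcal G_k$ in three steps, each uniform in $k$ and $\lambda$.

Inserting the factors $\psi(bk)$ and $e^{-\beta_r|k|^2}$ costs at most $C(b^2+\eps^2)$, because $f$ is of Schwartz class.

By (i), the one-dimensional marginals of $D$ are $O(\eps^2)$ in $L^2(\RR)$. By Plancherel's theorem, replacing $f_\theta$ by $f^\eps_\theta$ costs at most
\[
C\int_0^\infty p\,e^{-c\min((\eps p)^2,\eps p)}|\hat D(p\omega)|\,dp\le C\eps^{-3/2}\norm{\hat D(\cdot\,\omega)}_{L^2(\RR)}\le C\eps^{1/2}.
\]
Finally, $|\hat\nu-\hat f^\eps_\theta|(p\omega)\le C(1+p)\,d(\nu,f^\eps_\theta)$, so replacing $f^\eps_\theta$ by $\nu$ costs at most $C_\eps r_0$. Choosing first $\eps_0$, then $r_0$, and then $N$ large proves (ii).

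\end{document}
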